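\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremwn}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Maps of manifolds of the same dimension\\ with unavoidable multiple points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $h$-principles of Eliashberg and Ryabichev reduce the existence of a map with prescribed singularities between manifolds of the same dimension to a condition on tangent bundles. We show that the number of preimages obeys no such principle. For every odd prime $p$ we construct a closed parallelizable manifold of dimension $n=4p-3$ whose generic maps to $\R^n$ all have a fiber with at least $(n+3)/2$ points, and whose continuous maps to $\R^{n+1}$ all have a fiber with at least $(n+3)/4$ points. So in Gromov's problem on the cardinality of fibers no sublinear bound holds, even for parallelizable manifolds. We also show that the multiplicity is unbounded in every fixed codimension, and that for immersions of codimension one it is determined by homotopy theory up to an error of two.
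\end{abstract}

\section{Introduction}

Manifolds are smooth throughout the paper. The letter $M$ stands for a closed $n$-manifold and $p$ for an odd prime.

\subsection{Singularities and multiple points}\label{s:question}

A {\it $k$-fold point} of a map is a point of the target with at least $k$ preimages. The {\it multiplicity} of a map is the supremum of the cardinalities of its fibers.

The local singularities of maps between $n$-manifolds are flexible. Y.\,Eliashberg \cite{eliashberg} determined when a given hypersurface is the fold locus of a map. A.\,Ryabichev \cite{ryabichev} extended this to arbitrary generic singularities. To a compatible collection of generic germs along a nonempty subset of $M$ he assigns a twisted tangent bundle, and he proves that, for $n>1$, the germs are realized by a map homotopic to $f:M\to N$ exactly when this bundle is isomorphic to $f^*TN$. In particular, the singularities give no trouble for stably parallelizable manifolds. Each of them has a {\it fold map} to $\R^n$, that is, a map whose only singularities are folds. Each of them also immerses in $\R^{n+1}$ \cite{hirsch}.

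These theorems say nothing about the way in which different sheets overlap in the target. This side of the subject was taken up by M.\,Gromov \cite{gromov1,gromov2}, who asked how small the multiplicity of a map $M\to\R^n$ can be made. He records an upper bound linear in $n$, due to Eliashberg. On the other hand, the number $4$ suffices for orientable $3$-manifolds and for tori of all dimensions.

Characteristic classes can force a large multiplicity. For generic smooth maps this is seen from Thom polynomials. For continuous maps it was proved by R.\,Karasev \cite{karasev}, see also \cite{bk}. These bounds are local in origin and give nothing when the tangent bundle is trivial. So the global part of the problem is the following.

\begin{question}
Is there a number $k$ such that every closed parallelizable manifold, of any dimension $n$, has a map to $\R^n$ of multiplicity at most $k$? If not, can the linear bound be replaced by a sublinear one for such manifolds?
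\end{question}

As far as we know, the value $k=4$ has not been excluded before.

\subsection{Unavoidable multiple points}

Our main theorem answers both parts of the question in the negative.

\begin{theorem}\label{th:main}
For every odd prime $p$ there is a closed simply connected parallelizable manifold $M$ of dimension $n=4p-3$ with the following properties.
\begin{itemize}
\item[(a)] Every continuous map $M\to\R^{n+1}$ has multiplicity at least $p=(n+3)/4$. Hence so does every continuous map $M\to\R^n$ or $M\to S^n$.
\item[(b)] The maps that have a regular value with at least $2p=(n+3)/2$ preimages form an open dense subset of $C^\infty(M,\R^n)$.
\end{itemize}
\end{theorem}

By (b), every topologically stable map $M\to\R^n$ has multiplicity at least $2p$. For example, some parallelizable $9$-manifold needs six sheets. The order of growth is the best possible. For (a) this is elementary, since a map $M\to\R^{n+1}$ in general position has multiplicity at most $n+1$.

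Adding a fixed number of dimensions to the target does not restore a uniform bound.

\begin{theorem}\label{th:codim}
For all integers $c\ge0$ and $k\ge1$ there is a closed simply connected parallelizable manifold $M$, of some dimension $n$, such that every continuous map $M\to\R^{n+c}$ has a $k$-fold point.
\end{theorem}

Both theorems come from one obstruction (Proposition~\ref{pr:obstruction}). A stable framing of $M$ gives a class in the stable homotopy of $M$. If there is a continuous map without $p$-fold points, then the $p$-th James--Hopf invariant of this class can be pushed to the diagonal of $M^p$. We use unstable $p$-torsion in the homotopy groups of spheres to build manifolds for which this is impossible. For Theorem~\ref{th:main} the group in question is $\pi_{4p-3}(S^3)$.

\subsubsection*{Earlier work on multiple points}

The identification of the multiple points of an {\it immersion} with James--Hopf invariants is due to U.\,Koschorke and B.\,Sanderson \cite{ks}. P.\,Eccles \cite{eccles} showed how to compute with it by means of the Hurewicz homomorphism. These invariants depend on the framing, so they do not directly restrict maps with singularities. Our contribution is to bound the change that an arbitrary continuous map can cause, and to find manifolds on which the invariant survives every such change.

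Treating multiple points as zeros of an equivariant map on a configuration space is a standard method, see \cite{haefliger,karasev}. For {\it double} points it is classical that a stably parallelizable manifold need not embed in small codimension \cite{hls}.

\subsection{An $h$-principle up to two sheets}

For immersions of codimension one we also prove a converse: homotopy theory accounts for the multiplicity almost exactly. The space $C_kY$ of at most $k$ particles labelled by $Y$ is recalled in \S\ref{s:configurations}. For a stably parallelizable $M$ let $\kappa(M)$ be the least $k$ such that, for some stable framing, the class $[M]\in\pi^s_{n+1}(\Sigma M_+)$ comes from $\pi_{n+1}(C_k\Sigma M_+)$.

\begin{theorem}\label{th:h-principle}
Let $M$ be connected and stably parallelizable, $n\ge5$. Then the least multiplicity of an immersion $M\to\R^{n+1}$ lies between $\kappa(M)$ and $\kappa(M)+2$.
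\end{theorem}

\begin{corollary}\label{c:upper}
If $n\ge5$ and $M$ is simply connected and bounds a parallelizable manifold, then $M$ has an immersion in $\R^{n+1}$ of multiplicity at most $(n+7)/3$.
\end{corollary}

The manifolds we construct for Theorem~\ref{th:main} satisfy these assumptions. So within this class the bound of Theorem~\ref{th:main}(a) is asymptotically sharp up to a factor of $4/3$.

\subsection{Application to homotopy spheres}

We say that a fold map has {\it normal crossings} if its restriction to the fold locus is a self-transverse immersion. The standard sphere has such a map to $\R^n$ with two sheets. The multiplicity of these maps depends on the smooth structure.

\begin{theorem}\label{th:spheres}
For every odd prime $p$ there is a homotopy sphere of dimension $n=2p(p-1)-2$ all of whose fold maps to $\R^n$ with normal crossings have multiplicity at least $2p$.
\end{theorem}

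This is much easier than Theorem~\ref{th:main}, because a fold map lifts to an immersion. The underlying fact about immersions is close to the Kahn--Priddy theorem, cf.\ \cite{koschorke}. We do not know whether Theorem~\ref{th:spheres} holds for all generic maps. Nor do we know whether a linear lower bound as in Theorem~\ref{th:main} holds in every large dimension.

\subsection*{Structure of the paper}

In \S\ref{s:preliminaries} we state the results that we use. The obstruction is derived in \S\ref{s:obstruction}, where we also pass from codimension one to codimension zero. Theorems~\ref{th:main} and~\ref{th:codim} are proved in \S\ref{s:examples}. Theorems~\ref{th:h-principle} and~\ref{th:spheres} are proved in \S\ref{s:immersions}.

\section{Preliminaries}\label{s:preliminaries}

\subsection{Notation}

We put $q=2(p-1)$. Homology and cohomology have coefficients in $\F_p$ unless others are shown, and they are reduced for pointed spaces. We write $\Sigma$ for the reduced suspension, $X_+$ for $X$ with a disjoint base point, and $\pi^s_*$ for reduced stable homotopy groups. The Hurewicz homomorphism is $h:\pi_i^s(Y)\to H_i(Y)$. Its image is annihilated by every cohomology class of the form $P^jz$ with $j>0$, where $P^j$ is a Steenrod power.

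The symmetric group on $k$ letters is $\Sym_k$. We put $G=\Sym_p$ and denote by $W$ its representation $\R^p/\R$ of dimension $p-1$. A representation and the vector bundles associated with it are denoted by the same letter.

A {\it framing} of a manifold is a stable trivialization of its tangent bundle. A framed $M$ has a fundamental class $[M]\in\pi_n^s(M_+)$. A map $\psi:M\to X$ to a pointed space extends to a pointed map $M_+\to X$, and we say that $(M,\psi)$ {\it represents} $\psi_*[M]\in\pi_n^s(X)$.

\subsection{Configuration spaces and immersions}\label{s:configurations}

Let $Y$ be a connected pointed CW complex. Let $CY$ be the space of finite sets of particles in $\R^\infty$ labelled by points of $Y$, where a particle disappears when its label reaches the base point. It is filtered by the subspaces $C_kY$ of at most $k$ particles. The space $Y$ is a deformation retract of $C_1Y$, and
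$$C_kY/C_{k-1}Y=D_kY=(E\Sym_k)_+\wedge_{\Sym_k}Y^{\wedge k}.$$
There is a natural weak equivalence $CY\simeq\Omega^\infty\Sigma^\infty Y$ \cite{may}, so $\pi_i(CY)=\pi_i^s(Y)$.

The quotient map $C_pY\to D_pY$ extends to a natural stable map $CY\to D_pY$ \cite{cmt}. This gives the {\it James--Hopf invariant} and its Hurewicz image,
$$j_p:\pi_i^s(Y)\to\pi_i^s(D_pY),\qquad m_p=h\circ j_p:\pi_i^s(Y)\to H_i(D_pY).$$
They are natural with respect to pointed maps of spaces.

For a pointed complex $A$, the diagonal of $A$ gives maps
$$\delta:A\wedge C_kY\to C_k(A\wedge Y),\qquad \delta:A\wedge D_kY\to D_k(A\wedge Y).$$
For $A=S^c$ the first of them realizes the suspension isomorphism $\Sigma^c:\pi_i^s(Y)\to\pi_{i+c}^s(\Sigma^cY)$.

Let $c\ge1$. By Hirsch's theorem \cite{hirsch}, every framing of $M$ is induced by a self-transverse immersion $g:M\to\R^{n+c}$ with trivialized normal bundle. We call this a {\it framed immersion}. Put
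$$Z(g)=\{(x_1,\dots,x_p)\in M^p\ |\ x_i\ne x_j\text{ for }i\ne j,\ \ g(x_1)=\dots=g(x_p)\}.$$
This is a closed manifold of dimension $n+c-pc$ with a free action of $G$. The quotient $Z(g)/G$ is immersed in $\R^{n+c}$ with normal bundle $(\R^c)^p$. For any CW complex $X$, the space $D_p(\Sigma^cX_+)$ is the Thom space of $(\R^c)^p$ over $EG\times_GX^p$. So a map $M\to X$ makes $Z(g)/G$ into an element of $\pi^s_{n+c}(D_p\Sigma^cX_+)$.

\begin{theoremwn}[Koschorke and Sanderson \cite{ks}]
Let $\theta\in\pi^s_{n+c}(\Sigma^cX_+)$.
\begin{itemize}
\item[(KS1)] The class $\theta$ comes from $\pi_{n+c}(C_k\Sigma^cX_+)$ if and only if it is represented by a manifold over $X$ with a framed immersion in $\R^{n+c}$ of multiplicity at most $k$.
\item[(KS2)] If $\theta$ is represented by a manifold over $X$ with a framed immersion $g$, then $j_p(\theta)$ is represented by $Z(g)/G$.
\end{itemize}
\end{theoremwn}

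\subsection{Extended powers of odd spheres}

The next two lemmas are standard, cf.\ \cite{clm}. We include the short proofs.

\begin{lemma}\label{l:sign}
Let $c$ be odd. Let $H\subset\Sym_k$ be a subgroup of order prime to $p$ which contains a transposition. Then the Thom space of $(\R^c)^k$ over $BH$ has zero reduced homology with coefficients in any $\Z_{(p)}$-module. In particular, this holds for $D_kS^c$ when $1<k<p$.
\end{lemma}

\begin{proof}
By the Thom isomorphism we have to compute the homology of $H$ with coefficients twisted by the sign. It vanishes in positive degrees because $|H|$ is invertible. It vanishes in degree zero because a transposition acts by $-1$ and $2$ is invertible.
\end{proof}

\begin{lemma}\label{l:powers}
Let $c$ be odd. Then $H^*(D_pS^c)$ has a basis consisting of classes $z_i$ of degree $c+qi-1$ and classes $z_i'$ of degree $c+qi$, where $2i>c$. If $s\ge0$ and $2p^s>c$, then
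$$P^{p^s}z_{p^s}=(p-2)\,z_{2p^s}\ne0.$$
\end{lemma}

\begin{proof}
The space $D_pS^c$ is the $c$-fold suspension of the Thom space of $cW$ over $BG$. Write $H^*(B\Z/p)=\Lambda[x]\otimes\F_p[y]$, where $\deg x=1$ and $\deg y=2$. The Euler class of $cW$ over $B\Z/p$ is a nonzero multiple of $y^{c(p-1)/2}$. So the zero section identifies the cohomology of the Thom space over $B\Z/p$ with the ideal generated by this monomial.

The cohomology of the Thom space over $BG$ is the part of this ideal which is invariant under the normalizer of $\Z/p$. The normalizer acts through $\F_p^\times$, multiplying $x$ and $y$ by the same scalar. The invariants are spanned by $z_i=xy^{(p-1)i-1}$ and $z'_i=y^{(p-1)i}$ with $2i>c$. Finally, $P^jz_i=\binom{(p-1)i-1}{j}z_{i+j}$. For $i=j=p^s$ the upper entry equals $(p-2)p^s+(p^s-1)$, so the coefficient is $p-2$ by Lucas' theorem.
\end{proof}

\subsection{Homotopy groups of spheres}\label{s:groups}

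Let $J\subset\Omega S^3$ be the $(p-1)$-st stage of the James construction on $S^2$. It has one cell in each of the dimensions $0,2,\dots,2p-2$. We use the following classical facts, see \cite{james,toda-e2} and \cite[Ch.\,XIII]{toda}.
\begin{itemize}
\item[(S1)] $\pi_{4p-3}(S^3)$ contains an element of order $p$.
\item[(S2)] $\pi_{4p-3}(S^{2p+1})$ is finite of order prime to $p$.
\item[(S3)] The first even stable stem that contains $p$-torsion is $2p(p-1)-2$.
\item[(S4)] $\Sigma J\simeq S^3\vee S^5\vee\dots\vee S^{2p-1}$, and after localization at $p$ there is a fibration sequence $J\to\Omega S^3\to\Omega S^{2p+1}$.
\end{itemize}

\subsection{Parallelizable representatives}

\begin{lemma}\label{l:representative}
Let $X$ be a simply connected pointed complex and $n\ge7$. Every $\theta\in\pi_n^s(X)$ is represented by a framed manifold which is simply connected, parallelizable and framed null-bordant.
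\end{lemma}

\begin{proof}
The Pontryagin--Thom construction identifies $\pi_n^s(X)$ with the group of bordism classes over $X$ of framed null-bordant manifolds. Since $X$ is simply connected, framed surgery on $0$- and $1$-spheres gives a simply connected representative $M$.

A closed connected stably parallelizable manifold is parallelizable if $n$ is even and its Euler characteristic is zero, or if $n$ is odd and its mod $2$ semicharacteristic is zero \cite{bredon-kosinski}. Take connected sums of $M$ with copies of $S^2\times S^{n-2}$ and $S^3\times S^{n-3}$, framed as boundaries and mapped to a point. This does not change $\theta$. For odd $n$ each summand changes the semicharacteristic. For even $n$ the Euler characteristic of $M$ is even, and the two summands change it by $2$ and $-2$ respectively. So the required invariant can be made zero.
\end{proof}

\section{Multiple points of continuous maps}\label{s:obstruction}

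In this section $M$ is framed and $c$ is a positive odd integer.

\subsection{The fat diagonal}

Let $\Delta\subset M^p$ be the set of tuples with at least two equal entries. It contains the set $\Delta_0\cong M$ of tuples with all entries equal. For a $G$-invariant subset $A\subset M^p$ let $T(A)$ be the Thom space of $(\R^c)^p$ over $EG\times_GA$. The inclusion $T(\Delta_0)\to T(M^p)$ is the map
$$\delta:M_+\wedge D_pS^c\to D_p(\Sigma^cM_+).$$
We fix an equivariant triangulation of $M^p$ in which $\Delta$ and $\Delta_0$ are subcomplexes \cite{illman}.

\begin{lemma}\label{l:diagonal}
The inclusion $T(\Delta_0)\to T(\Delta)$ induces an isomorphism on $\pi_*^s\otimes\Z_{(p)}$.
\end{lemma}

\begin{proof}
The space $\Delta$ is obtained from $\Delta_0$ by attaching finitely many equivariant cells $G/H\times D^i$. Here $H$ is the stabilizer of a tuple whose entries are neither all distinct nor all equal. So $H$ is a product of symmetric groups on fewer than $p$ letters, and it contains a transposition. By Lemma~\ref{l:sign}, attaching such a cell does not change the $\Z_{(p)}$-homology of the Thom space. The stable Whitehead theorem completes the proof.
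\end{proof}

\subsection{The obstruction}

\begin{proposition}\label{pr:obstruction}
Suppose there is a continuous map $f:M\to\R^{n+c}$ without $p$-fold points. Then
$$m_p(\Sigma^c[M])=\delta_*h(\zeta)\quad\text{for some}\quad\zeta\in\pi^s_{n+c}(M_+\wedge D_pS^c).$$
\end{proposition}

\begin{proof}
Let $F=M^p\setminus\Delta$, and let $V$ be the quotient of $(\R^{n+c})^p$ by its diagonal. A map $u:M\to\R^{n+c}$ gives an equivariant map
$$F\to V,\qquad (x_1,\dots,x_p)\mapsto[u(x_1),\dots,u(x_p)].$$
Since $G$ acts freely on $F$, this is a section $\hat u$ of the vector bundle $V$ over the manifold $F/G$.

Choose a framed immersion $g:M\to\R^{n+c}$ inducing the framing of $M$. The section $\hat g$ is transverse to zero, and its zero set is $Z(g)/G$. The section $\hat f$ has no zeros, so it can be approximated by a smooth section without zeros. Join $\hat g$ to the latter by a smooth section over $F/G\times[0,1]$ which is transverse to zero. Let $B\subset F\times[0,1]$ be the preimage of its zero set. Then $B$ is a $G$-invariant submanifold, it is closed as a subset of $F\times[0,1]$, and $\partial B=Z(g)\times0$. It need not be compact.

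Transversality and the normal framing of $g$ give equivariant isomorphisms of bundles over $B$:
$$TB\oplus V\cong T(M^p)\oplus\R,\qquad T(M^p)\oplus(\R^c)^p\cong(\R^{n+c})^p\cong V\oplus\R^{n+c}.$$
Pass to $B/G$ and add a stable inverse of $V$. We obtain a stable trivialization of $T(B/G)\oplus(\R^c)^p$. Its restriction to the boundary defines a class
$$\alpha=[Z(g)/G]\in\pi^s_{n+c}(T(M^p)).$$
The homology class $h(\alpha)$ depends on this trivialization only through the orientation that it induces on $Z(g)$. Up to an overall sign, this is the orientation of $Z(g)$ as the transverse intersection of $g^p$ with the diagonal of $(\R^{n+c})^p$. The same is true of the normal structure in (KS2). Therefore $h(\alpha)=\pm m_p(\Sigma^c[M])$.

Now we cut off the ends of $B$. Embed $M$ in a Euclidean space and put $\rho=\prod_{i<j}|x_i-x_j|^2$. This is a smooth invariant function on $M^p$ with zero set $\Delta$. Let $U$ be an invariant neighborhood of $\Delta$ which equivariantly deformation retracts onto $\Delta$. Choose a regular value $\eps>0$ of $\rho|_B$ so small that $\{\rho\le\eps\}\subset U$ and $\rho>\eps$ on the compact set $Z(g)$.

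Then $B\cap\{\rho\ge\eps\}$ is a compact free $G$-manifold. Its quotient, with the trivialization constructed above, is a bordism from $Z(g)/G$ to a manifold over $EG\times_GU$. Hence $\alpha$ comes from $\pi^s_{n+c}(T(\Delta))$. By Lemma~\ref{l:diagonal}, some multiple of $\alpha$ prime to $p$ comes from $\pi^s_{n+c}(T(\Delta_0))$. This multiple is invertible in $\F_p$, and the proposition follows.
\end{proof}

We will apply the obstruction in the following form.

\begin{corollary}\label{c:criterion}
Let $X$ be a connected pointed finite complex and $\theta\in\pi_n^s(X)$. Suppose that
\begin{itemize}
\item[(i)] the class $m_p(\Sigma^c\theta)\in H_{n+c}(D_p\Sigma^cX)$ is nonzero, and
\item[(ii)] the group $H^{n+c}(X\wedge D_pS^c)$ is spanned by classes $P^jz$ with $j>0$.
\end{itemize}
If $(M,\psi)$ represents $\theta$, then every continuous map $M\to\R^{n+c}$ has a $p$-fold point.
\end{corollary}

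\begin{proof}
Suppose some map has none. Both $m_p$ and $\delta$ are natural with respect to $\psi:M_+\to X$. So Proposition~\ref{pr:obstruction} gives $m_p(\Sigma^c\theta)=\delta_*h(\zeta)$ for some $\zeta\in\pi^s_{n+c}(X\wedge D_pS^c)$. By (ii) we have $h(\zeta)=0$, which contradicts (i).
\end{proof}

\subsection{From codimension one to codimension zero}

Fix a volume form on $M$. For a smooth map $f:M\to\R^n$ consider the lift
$$\tilde f=(f,\det df):M\to\R^{n+1}.$$

\begin{lemma}\label{l:lift}
Suppose $\tilde f$ has a $p$-fold point. Then $f$ is a $C^\infty$-limit of maps that have a regular value with at least $2p$ preimages. If $f$ is a fold map with normal crossings, then $f$ itself has such a value.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_p$ be distinct points with $\tilde f(x_i)=(y,t)$.

Suppose $t\ne0$. Every regular value near $y$ has $p$ preimages near the $x_i$, at which the Jacobian has the sign of $t$. The map $f$ has degree zero, so this value has at least $p$ preimages of the opposite sign as well.

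Suppose $t=0$. A singular matrix is a limit of matrices with positive determinant. So we can add to $f$ arbitrarily small terms, supported near the $x_i$ and vanishing at the $x_i$, which make the Jacobian positive at all these points. The previous argument applies to the perturbed map.

Finally, let $t=0$ and let $f$ be a fold map with normal crossings. Then $p$ fold hypersurfaces meet transversely at $y$, and each has two sheets on one of its sides. By transversality the intersection of these sides is a nonempty open set. A regular value in it has at least $2p$ preimages.
\end{proof}

\section{Construction of the manifolds}\label{s:examples}

\subsection{A complex with a stably spherical top cell}\label{s:complex}

In this subsection and the next one $n=4p-3$. Let $r:\Sigma J\to S^3$ be the adjoint of the inclusion $J\to\Omega S^3$.

\begin{lemma}\label{l:phi}
There is a stably null-homotopic map $\phi:S^{n-1}\to J$ such that the order of $w=r\circ\Sigma\phi\in\pi_n(S^3)$ is divisible by $p$.
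\end{lemma}

\begin{proof}
By (S4) and (S2), the homomorphism $\pi_{n-1}(J)\to\pi_{n-1}(\Omega S^3)=\pi_n(S^3)$ is surjective after localization at $p$. By (S1) we can therefore choose $\phi$ so that the order of $w$ is divisible by $p$.

By (S4), the group $\pi^s_{n-1}(J)$ is a sum of stable stems of even degrees between $2p-2$ and $4p-6$. Since $4p-6<2p(p-1)-2$, it is finite of order prime to $p$ by (S3). Multiply $\phi$ by this order.
\end{proof}

We define
$$X=J\cup_\phi e^n,\qquad K=S^3\cup_we^{n+1}.$$
The map $r$ extends to a map $\bar r:\Sigma X\to K$ of degree one on the top cell. Since $\phi$ is stably trivial, there is a class in $\pi_n^s(X)$ of degree one on the top cell.

\begin{lemma}\label{l:nonzero}
If $\theta\in\pi_n^s(X)$ and $h(\theta)\ne0$, then $m_p(\Sigma\theta)\ne0$.
\end{lemma}

\begin{proof}
By naturality it suffices to show that $m_p(\eta)\ne0$, where $\eta=\bar r_*\Sigma\theta\in\pi_{n+1}(CK)$. The degree of $\eta$ on the top cell of $K$ is prime to $p$.

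Let $\iota\in H_3(K)$ and $e\in H_{n+1}(K)$ be generators. By \cite[Part I, \S4]{clm}, the homology of $CK$ is the free graded commutative algebra on the admissible Dyer--Lashof operations of sufficient excess applied to $\iota$ and $e$. In positive degrees up to $n+2=4p-1$ it has the basis
$$\iota,\qquad e,\qquad \beta Q^2\iota\ \ (\text{degree }n+1),\qquad Q^2\iota\ \ (\text{degree }n+2).$$
Here $\beta$ is the Bockstein homomorphism. The last two classes come from $C_pK$ and have nonzero images in $H_*(D_pK)$, while $\iota$ and $e$ map to zero there.

It follows that $H_i(CK,K;\Z_{(p)})$ is zero for $i\le n$ and is $\Z/p$ for $i=n+1$. Both spaces are $2$-connected, so the relative Hurewicz theorem gives an isomorphism
$$\pi_{n+1}(CK,K)\otimes\Z_{(p)}\to H_{n+1}(CK,K)=\F_p\cdot\beta Q^2\iota.$$

Suppose $m_p(\eta)=0$. Then $\beta Q^2\iota$ does not occur in the Hurewicz image of $\eta$ in $H_{n+1}(CK)$, so $\eta$ vanishes in $\pi_{n+1}(CK,K)\otimes\Z_{(p)}$. Hence a multiple of $\eta$ prime to $p$ comes from a map $S^{n+1}\to K$. Let $d$ be the degree of this map on the top cell. It is prime to $p$. The exact sequence
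$$\pi_{n+1}(K)\to\pi_{n+1}(K,S^3)=\Z\to\pi_n(S^3)$$
gives $dw=0$. This contradicts Lemma~\ref{l:phi}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

\begin{proof}
Choose $\theta\in\pi_n^s(X)$ with $h(\theta)\ne0$, and represent it by a manifold $M$ as in Lemma~\ref{l:representative}. We verify the conditions of Corollary~\ref{c:criterion} for $c=1$. Condition (i) is Lemma~\ref{l:nonzero}.

The reduced cohomology of $X$ lies in degrees $2,4,\dots,q$ and $n=2q+1$. By Lemma~\ref{l:powers}, that of $D_pS^1$ lies in degrees $qi$ and $qi+1$ with $i\ge1$. The only way to write $n+1=2q+2$ as a sum of two such degrees is $2+2q$. So $H^{n+1}(X\wedge D_pS^1)$ is spanned by $u\otimes z_2$, where $u$ generates $H^2(X)$. Since $P^1u\in H^{q+2}(X)=0$, the Cartan formula gives
$$P^1(u\otimes z_1)=(p-2)\,u\otimes z_2.$$
This proves (ii), and hence part (a).

By (a) and Lemma~\ref{l:lift}, the set of maps described in (b) is dense. It is also open. Indeed, if $f$ has $2p$ regular points with the same image, then for every nearby map the images of small disjoint neighborhoods of these points contain a common open set. This set contains a regular value.
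\end{proof}

\begin{remark}
The proof uses only that $M$ is stably parallelizable and has a map to $X$ which is nonzero on $H_n$. So the conclusions (a) and (b) hold for every closed stably parallelizable $n$-manifold that maps to $M$ with degree prime to $p$.
\end{remark}

\subsection{Proof of Theorem~\ref{th:codim}}

This time we prescribe the multiple point manifold first, and then build $X$ to fit it.

\begin{proof}
We may increase $c$ and $k$. So let $c$ be odd and let $k=p$ be an odd prime.

\smallskip
{\it Step 1. A lens space.}
Put $b=c+2$. The subgroup $\Z/p\subset G$ acts freely on the unit sphere of $bW$. Let $L$ be the quotient. It has dimension $t=b(p-1)-1$, and $TL\oplus\R\cong bW$.

The bundle $W$ over $L$ is induced from an even-dimensional skeleton of the infinite lens space $B\Z/p$. The reduced integral homology of such a skeleton is $p$-torsion, so its reduced $KO$-group is a finite $p$-group. Hence we can choose $s$ so large that
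$$p^sW\text{ is stably trivial over }L,\qquad 2p^s>c,\qquad l:=4p^s-b>t.$$
The number $l$ is odd, and $TL\oplus(\R^l)^p$ is stably trivial. So $L\to BG$ defines a class
$$\lambda\in\pi_n^s(D_pS^l),\qquad n=pl+t=l+2qp^s-1.$$

We claim that the image of $\Sigma^ch(\lambda)$ under $\delta:\Sigma^cD_pS^l\to D_pS^{l+c}$ is nonzero. This map of Thom spaces is induced by an inclusion of bundles with complement $cW$. So in homology it is the cap product with the Euler class of $cW$. This product takes $[L]$ to the class of the lens space $S(2W)/(\Z/p)$, which generates $H_{2p-3}(B\Z/p)$. Since $l+c$ is even, the coefficients over $BG$ are now untwisted. The generator has a nonzero image in $H_{2p-3}(BG)$, because the class $xy^{p-2}$ extends to $BG$. The claim follows.

\smallskip
{\it Step 2. The complex.}
By Lemma~\ref{l:sign}, the map $C_pS^l/S^l\to D_pS^l$ is an equivalence after localization at $p$. So after localization the pair $(C_pS^l,S^l)$ is $(pl-1)$-connected. The sphere $S^l$ is $(l-1)$-connected and $n\le pl+l-1$. By the Blakers--Massey and Freudenthal theorems, the homomorphism
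$$\pi_n(C_pS^l,S^l)\to\pi_n^s(D_pS^l)$$
is surjective after localization. Choose a map $\xi:(D^n,S^{n-1})\to(C_pS^l,S^l)$ which goes to a multiple of $\lambda$ prime to $p$. Let
$$X=S^l\cup e^n,$$
with the cell attached by $\xi|_{S^{n-1}}$.

The disc $\xi$ and the cell $e^n\subset X\subset C_1X$ have the same boundary. Together they form a map $S^n\to C_pX$, which defines a class $\theta\in\pi_n^s(X)$. The projection $C_pX\to D_pX$ collapses $e^n$. So, up to a nonzero scalar, $m_p(\Sigma^c\theta)$ is the image of the class from Step~1 under
$$H_{n+c}(D_pS^{l+c})\to H_{n+c}(D_p\Sigma^cX).$$
This homomorphism is injective, because $H_*(D_pY)$ is a functor of the graded vector space $H_*(Y)$ \cite{clm} and $H_*(S^{l+c})$ is a direct summand of $H_*(\Sigma^cX)$. Thus condition (i) of Corollary~\ref{c:criterion} holds.

\smallskip
{\it Step 3. The diagonal.}
Let $u$ generate $H^l(X)$. By Lemma~\ref{l:powers} we have $H^c(D_pS^c)=0$, and so $H^{n+c}(X\wedge D_pS^c)$ is spanned by $u\otimes z_{2p^s}$. Since $n-l$ is odd, $P^ju=0$ for all $j>0$. Therefore
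$$P^{p^s}(u\otimes z_{p^s})=(p-2)\,u\otimes z_{2p^s},$$
and condition (ii) holds. It remains to represent $\theta$ as in Lemma~\ref{l:representative}.
\end{proof}

\section{Immersions and fold maps}\label{s:immersions}

We will use the following observation. Suppose an immersion has multiplicity at most $k$ on a compact set. Then the same bound holds on some neighborhood of this set, and it persists under $C^1$-small perturbations. Indeed, all nearby immersions are injective on balls of a fixed radius. So a sequence of $(k+1)$-tuples violating the bound would have a limit with distinct entries.

\subsection{Proof of Theorem~\ref{th:h-principle}}

\begin{proof}
An immersion $M\to\R^{n+1}$ has trivial normal bundle, and it can be made self-transverse without increasing its multiplicity. So the lower bound follows from (KS1).

Let $k=\kappa(M)$ and give $M$ a framing for which this value is attained. By (KS1) there are a framed immersion $g':M'\to\R^{n+1}$ of multiplicity at most $k$, a framed bordism $B$ from $M'$ to $M$, and a map $\pi:B\to M$ which is the identity on $M$. We will show that the passage from $M'$ to $M$ costs at most two sheets.

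Put $m=\lfloor(n+1)/2\rfloor$. By framed surgery on the interior of $B$ below the middle dimension \cite[Th.\,1.2]{wall-book}, we may assume that $\pi$ is $m$-connected. Since $\pi$ is a retraction, the pair $(B,M)$ is $(m-1)$-connected. We have $m-1\le\dim B-4$. So by Wall's theorem on geometrical connectivity \cite{wall}, the bordism $B$ has a handle decomposition on $M$ without handles of index less than $m$. Dually, $B$ is built on $M'$ from handles of index at most
$$d=n+1-m\le(n+2)/2.$$

Take a corresponding Morse function and a gradient-like vector field. Let $A$ be the union of the descending manifolds of the critical points. It is a finite union of submanifolds of dimension at most $d$. The set $M'\cup A$ is compact, and the flow compresses $B$ into an arbitrary neighborhood of it.

The pair $(B,M')$ has cells only in dimensions at most $n$. So the framing of $B$ destabilizes, relative to $M'$, to a trivialization of $TB$. By the relative $h$-principle for immersions of open manifolds (see \cite{hirsch-open} and \cite[\S2.5]{ryabichev}), $g'$ extends to an immersion $g:B\to\R^{n+1}$.

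Since $3d<2(n+1)$, multijet transversality allows us to perturb $g$ so that no three points of $A\setminus M'$ have the same image. The multiplicity on $M'$ remains at most $k$. Hence $g$ has multiplicity at most $k+2$ on $M'\cup A$, and therefore on a neighborhood of this set. Compress $B$ into this neighborhood and restrict $g$ to the image of $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:upper}]
Give $M$ a framing that bounds. Then $[M]$ comes from the second summand of $\Sigma M_+\simeq S^1\vee\Sigma M$. The space $Y=\Sigma M$ is $2$-connected, so up to homotopy $CY$ is obtained from $C_kY$ by attaching cells of dimension at least $3(k+1)$. Thus $\pi_{n+1}(C_kY)\to\pi_{n+1}(CY)$ is surjective for $k=\lfloor(n+1)/3\rfloor$. So $\kappa(M)\le(n+1)/3$, and Theorem~\ref{th:h-principle} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{th:spheres}}

\begin{lemma}\label{l:circle}
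For $i\ge2$ we have $\pi_i(C_{p-1}S^1)\otimes\Z_{(p)}=0$.
\end{lemma}

\begin{proof}
For $k\ge2$, the space $C_kS^1$ is obtained from $C_{k-1}S^1$ by attaching the disc bundle of $\R^k$ over $B\Sym_k$ along its sphere bundle. So $\pi_1(S^1)$ surjects onto $\pi_1(C_{p-1}S^1)$. It also injects, since it maps isomorphically to $\pi_1(CS^1)$.

The universal cover of $C_{p-1}S^1$ is therefore infinite cyclic. It is trivial over each of the disc bundles, because $\Sym_k$ is finite. Hence it is obtained from a contractible space by attaching copies of these disc bundles with $1<k<p$. By Lemma~\ref{l:sign} it is $\Z_{(p)}$-acyclic, and the Hurewicz theorem gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spheres}]
By (S3), the stable stem of degree $n=2p(p-1)-2$ contains an element of order $p$. Its order is odd, so it is represented by a framed homotopy sphere $M$ \cite{km}. A change of framing changes this class by an element of the image of the $J$-homomorphism, which has no odd torsion in even stems. So the bordism class of every framing of $M$ has a nonzero $p$-component. By (KS1) with $X$ a point and Lemma~\ref{l:circle}, every immersion $M\to\R^{n+1}$ has a $p$-fold point.

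Let $f:M\to\R^n$ be a fold map with normal crossings. At a fold point the kernel of $df$ is a line, and the derivative of $\det df$ along this line is nonzero. So $\tilde f$ is an immersion. It has a $p$-fold point, and Lemma~\ref{l:lift} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bk} P.\,Blagojevi\'c, R.\,Karasev, {\it Local multiplicity of continuous maps between manifolds}, arXiv preprint, 2016.

\bibitem{bredon-kosinski} G.\,Bredon, A.\,Kosinski, {\it Vector fields on $\pi$-manifolds}, Ann. of Math. 84 (1966), 85--90.

\bibitem{clm} F.\,Cohen, T.\,Lada, J.\,P.\,May, {\it The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{cmt} F.\,Cohen, J.\,P.\,May, L.\,Taylor, {\it Splitting of certain spaces $CX$}, Math. Proc. Cambridge Philos. Soc. 84 (1978), 465--496.

\bibitem{eccles} P.\,Eccles, {\it Multiple points of codimension one immersions of oriented manifolds}, Math. Proc. Cambridge Philos. Soc. 87 (1980), 213--220.

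\bibitem{eliashberg} Y.\,Eliashberg, {\it On singularities of folding type}, Math. USSR-Izv. 4 (1970), 1119--1134.

\bibitem{gromov1} M.\,Gromov, {\it Singularities, expanders and topology of maps. Part 1}, Geom. Funct. Anal. 19 (2009), 743--841.

\bibitem{gromov2} M.\,Gromov, {\it Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010), 416--526.

\bibitem{haefliger} A.\,Haefliger, {\it Plongements diff\'erentiables dans le domaine stable}, Comment. Math. Helv. 37 (1962/63), 155--176.

\bibitem{hirsch} M.\,Hirsch, {\it Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959), 242--276.

\bibitem{hirsch-open} M.\,Hirsch, {\it On imbedding differentiable manifolds in euclidean space}, Ann. of Math. 73 (1961), 566--571.

\bibitem{hls} W.\,C.\,Hsiang, J.\,Levine, R.\,Szczarba, {\it On the normal bundle of a homotopy sphere embedded in Euclidean space}, Topology 3 (1965), 173--181.

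\bibitem{illman} S.\,Illman, {\it Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group}, Math. Ann. 233 (1978), 199--220.

\bibitem{james} I.\,James, {\it Reduced product spaces}, Ann. of Math. 62 (1955), 170--197.

\bibitem{karasev} R.\,Karasev, {\it Multiplicity of continuous maps between manifolds}, arXiv preprint, 2010.

\bibitem{km} M.\,Kervaire, J.\,Milnor, {\it Groups of homotopy spheres: I}, Ann. of Math. 77 (1963), 504--537.

\bibitem{koschorke} U.\,Koschorke, {\it Multiple points of immersions, and the Kahn--Priddy theorem}, Math. Z. 169 (1979), 223--236.

\bibitem{ks} U.\,Koschorke, B.\,Sanderson, {\it Self-intersections and higher Hopf invariants}, Topology 17 (1978), 283--290.

\bibitem{may} J.\,P.\,May, {\it The geometry of iterated loop spaces}, Lecture Notes in Math. 271, Springer, 1972.

\bibitem{ryabichev} A.\,Ryabichev, {\it Maps of manifolds of the same dimension with prescribed Thom-Boardman singularities}, arXiv:1810.10990.

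\bibitem{toda-e2} H.\,Toda, {\it On the double suspension $E^2$}, J. Inst. Polytech. Osaka City Univ. Ser. A 7 (1956), 103--145.

\bibitem{toda} H.\,Toda, {\it Composition methods in homotopy groups of spheres}, Ann. of Math. Studies 49, Princeton Univ. Press, 1962.

\bibitem{wall} C.\,T.\,C.\,Wall, {\it Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971), 597--604.

\bibitem{wall-book} C.\,T.\,C.\,Wall, {\it Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
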